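\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{The Parabolic Profile of a Polymer Brush}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a polymer brush in three dimensions. Gaussian chains of $N$ monomers are grafted with density $\sigma$ to a hard wall, and the monomers interact through an arbitrary short-range repulsion of excluded volume $v$. Hard spheres are allowed. We prove that if $v^2\ll\sigma\ll 1/v$ and the chains are strongly stretched, then the monomer density converges to a parabola which vanishes at height $(12/\pi^2)^{1/3}N(v\sigma)^{1/3}$. We also find the limiting law of the chain trajectories, and the free energy of the brush under compression. This establishes the Alexander--de Gennes scaling law and the predictions of Milner, Witten and Cates in this range, starting from the interacting chains.
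\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A polymer brush is a layer of long chains, each attached by one end to a surface. If the chains are grafted densely, their mutual repulsion forces them to stretch away from the surface. Brushes are used to stabilize colloids and to lubricate surfaces, and they are one of the basic many-chain systems of polymer physics.

Alexander \cite{Al} and de Gennes \cite{dG} predicted that chains of length $N$, with grafting density $\sigma$ and excluded volume $v$, form a layer whose height is of order $N(v\sigma)^{1/3}$. In their picture the density is constant and the free ends lie at the top. Milner, Witten and Cates \cite{MWC}, and independently Zhulina and coworkers (see \cite{ZBP}), reached a much more precise prediction by developing an idea of Semenov \cite{Se}. They found that the density should be a parabola, that each chain should follow a sine arc, and that the free ends should be spread through the whole layer. Their theory also gives the force needed to compress a brush, in good agreement with experiment \cite{Mi}.

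These predictions involve two approximations. The interaction is replaced by a deterministic self-consistent field, and each chain is replaced by its most likely path in that field. The second step has been examined by formal expansions and numerically, see Netz and Schick \cite{NS} and Kim and Matsen \cite{KM}. We know of no rigorous derivation of the profile, or of the scaling law for the height, from a model of interacting chains. The closest mathematical work appears to be that of Mueller and Neuman \cite{MN2} on star polymers with a soft repulsion. They determine the order of the radius up to logarithms in two dimensions, and give bounds in three dimensions.

Here we prove the brush predictions in three dimensions, with their constants. The result holds throughout the range $v^2\ll\sigma\ll1/v$, known as the marginal solvent regime. There are two obstacles. First, for hard spheres the energy takes only the values $0$ and $\infty$, and the interaction is not positive definite. Second, the free energy which a chain spends on avoiding itself at short distances is at least of order $vN$. When $\sigma\ll\sqrt v$ this is far larger than the free energy $N(v\sigma)^{2/3}$ which determines the profile. It must therefore cancel between the upper and lower bounds.

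\subsection{Setup}

Let $f:\R^3\to[0,1]$ be an even measurable function which vanishes outside the unit ball, and let
\[
v=\int_{\R^3}f(x)\,dx>0 .
\]
We think of $f$ as $1-e^{-V}$ for a pair potential $V\geq0$. For hard spheres, $f$ is the indicator of a ball.

Let $\sigma>0$ and $L>2$ be such that $L\sqrt\sigma$ is an integer, and let $\T=(\R/L\Z)^2$. The anchors $x_1,\dots,x_M$, where $M=\sigma L^2$, form a square grid of spacing $\sigma^{-1/2}$ in $\T\times\{0\}$. Let $B^1,\dots,B^M$ be independent standard three-dimensional Brownian motions started from the anchors. The monomers of chain $a$ are the points $B^a_t$, $t=1,\dots,N$. We call the third coordinate $Y^a_t$ of $B^a_t$ its height. Set
\[
u=(v\sigma)^{1/3}.
\]
We fix $D\in(0,\infty]$ and place a second wall at height $DNu$, so that $D=\infty$ gives the free brush. Define
\[
\cE=\prod_{(a,t)}\mathbf 1\{0<Y^a_t<DNu\}\prod_{\{(a,t),(a',t')\}}\big(1-f(B^a_t-B^{a'}_{t'})\big).
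\]
The second product runs over unordered pairs of distinct monomers, and in it $f$ is extended periodically to $\T\times\R$. The partition function and the brush measure are
\[
Z=E[\cE],\qquad Q(\cdot)=Z^{-1}E[\cE\,;\,\cdot\,].
\]
The partition function of one chain in $\R^3$, with no walls, is
\[
\sz_n=E\prod_{1\le s<t\le n}\big(1-f(B_s-B_t)\big).
\]

Let $z^a\in C[0,1]$ be the linear interpolation of the values $z^a(t/N)=Y^a_t/(Nu)$, $t=0,\dots,N$. Our object of study is the empirical measure
\[
\Pi=\frac1M\sum_{a=1}^M\delta_{z^a}.
\]
All limits are taken along an arbitrary sequence of parameters $(f,\sigma,N,L)$ such that $N\to\infty$ and
\begin{equation}\label{regime}
v\sigma\to0,\qquad \frac{\sigma}{v^2}\to\infty,\qquad \frac{Nu^2}{\log N}\to\infty,\qquad Lu\to\infty .
\end{equation}
The first two conditions say that $u\to0$ and $v/u\to0$.

\subsection{Statement of the main result}

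Let
\[
\omega=\frac\pi2,\qquad h=\min\big\{D,(12/\pi^2)^{1/3}\big\},\qquad \alpha=\frac1h+\frac{\omega^2h^2}{6}.
\]
We define two probability densities on $[0,h]$ by
\begin{equation}\label{profile}
\rho_*(y)=\alpha-\frac{\omega^2y^2}{2},\qquad
e_*(y)=\omega^2y\sqrt{h^2-y^2}+\frac{\rho_*(h)\,y}{\sqrt{h^2-y^2}} .
\end{equation}
Note that $\rho_*(h)=0$ when $D\geq(12/\pi^2)^{1/3}$. Let $\Pi_*$ be the law of the path $s\mapsto\zeta\sin(\omega s)$, where $\zeta$ has density $e_*$.

\begin{theorem}\label{main}
Assume \eqref{regime}. Then the following hold.
\begin{itemize}
\item[\textbf{(i)}] The free energy satisfies
\[
-\frac{1}{MNu^2}\log\frac{Z}{\sz_N^M}\longrightarrow F_*:=\frac1{2h}+\frac{\pi^2h^2}{24}-\frac{\pi^4h^5}{1440}.
\]
\item[\textbf{(ii)}] In $Q$-probability, $\Pi$ converges weakly to $\Pi_*$ on $C[0,1]$. In particular, on the scale $Nu$, the empirical distribution of the monomer heights converges to $\rho_*(y)\,dy$, and that of the heights of the free ends converges to $e_*(y)\,dy$.
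\end{itemize}
\end{theorem}

\begin{remark}
The limits depend on the potential only through $v$. With $h_0=(12/\pi^2)^{1/3}$ and $y=h/h_0$, we have
\[
F_*=\frac1{2h_0}\Big(\frac1y+y^2-\frac{y^5}{5}\Big),
\]
which is the compression law of \cite{MWC}. There is no upper bound on $N$ or $L$ in \eqref{regime}, so these may tend to infinity arbitrarily fast.
\end{remark}

\begin{remark}
The conclusion is not expected to hold without the first two conditions in \eqref{regime}. If $v\sigma$ is of order one, hard spheres occupy a positive fraction of the volume, and higher virial coefficients matter. If $\sigma\ll v^2$, the chains should look locally like self-avoiding walks, and the predicted profile involves the unknown exponent $\nu$. We prove nothing in these two regimes. Apart from the logarithm, the third condition says that the height $Nu$ is much larger than the size $\sqrt N$ of a Gaussian chain.
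\end{remark}

\subsection{Outline of the proof}

Fix a small $\eps>0$ and let
\[
\ell=\lfloor\eps/u^2\rfloor,\qquad \kappa=v\sqrt\ell,\qquad N'=N+\tfrac12 .
\]
By \eqref{regime} we have $\kappa\to0$, $\ell\to\infty$, $\sigma\ell\to\infty$, $\ell=o(N)$ and $\sqrt\ell=o(L\wedge Nu)$.

We divide $[0,N']$ into consecutive intervals. The first ones have lengths $\frac12,1,2,4,\dots$, up to the largest power of two not exceeding $\ell$. Next comes one interval of integer length in $[1,\ell]$, chosen so that all the remaining intervals can have length $\ell$. The corresponding pieces of the chains are called \emph{blocks}. The remaining intervals give the \emph{full} blocks, and the $O(\log N)$ earlier ones give the \emph{short} blocks. The positions of the chains at the cut times form the \emph{skeleton}. No skeleton point is a monomer.

For an integer $n\geq1$ let $\nu_n$ be Wiener measure on $[0,n]$, weighted by
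\[
\sz_n^{-1}\prod_{1\le s<t\le n}\big(1-f(B_{s-1/2}-B_{t-1/2})\big).
\]
Let $\nu_{1/2}$ be Wiener measure and $\sz_{1/2}=1$. Let $P^*$ be the law under which the blocks, seen from their starting points, are independent, and a block of length $n$ has law $\nu_n$. Let $\sZ$ be the product of the numbers $\sz_n$ over the blocks of one chain. Then for $X\geq0$,
\begin{equation}\label{factor}
E[\cE X]=\sZ^M E^*[\cE^*X].
\end{equation}
Here $\cE^*\in[0,1]$ contains the walls, the interaction between different blocks, and the interaction of each block with its own periodic images. We write
\[
\Sigma=E^*[\cE^*\mid\text{skeleton}].
\]

Thus the large self-energy is contained in $\sZ$, and it never has to be computed. The rest of the argument has three parts.
\begin{enumerate}
\item We bound $Z/\sZ^M$ from below in Sections \ref{s-lower} and \ref{s-trial}, using a drifted skeleton and the Lov\'asz local lemma.
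\item We bound $\Sigma$ from above in Section \ref{s-upper}, using Suen's inequality. This replaces the interaction by an external field.
\item We deduce Theorem \ref{main} in Section \ref{s-tail} from Wirtinger's inequality.
\end{enumerate}
All three parts use the fact that $\nu_n$ is close to Gaussian on large scales, which is proved in Section \ref{s-block}.

The combination of a drift with Jensen's inequality is used for soft repulsions by Mueller and Neuman \cite{MN1,MN2}. Block decompositions for weakly interacting polymers appear in van der Hofstad, den Hollander and K\"onig \cite{HHK}. The division into cells in Section \ref{s-upper} is similar to the one used by Lieb and Yngvason \cite{LY} for the dilute Bose gas.

Limits are always taken with $\eps$ fixed, and inequalities are understood to hold far enough along the sequence. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on $\eps$ and on the other fixed parameters. The constants $C,c$ do not depend on $\eps$. They depend on the parameter $A$ introduced below only when this is indicated.

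\section{Lower Bound on the Partition Function}\label{s-lower}

Our first goal is the following estimate.

\begin{prop}\label{p-lower}
For each $\delta>0$ there is $\eps_0=\eps_0(\delta,D)>0$ such that, for $\eps<\eps_0$,
\[
\liminf\frac1{MNu^2}\log\frac Z{\sZ^M}\geq-F_*-\delta .
\]
\end{prop}

\subsection{Estimates for one block}

Let $g_n$ be the density of $B_n$ under $\nu_n$, let $p_t$ be the density of $N(0,tI)$ on $\R^3$, and let $\kappa_n=v\sqrt n$.

\begin{prop}\label{p-block}
There are absolute constants $c_0,C>0$ with the following properties.
\begin{itemize}
\item[\textbf{(i)}] If $\kappa_n\le c_0$, then for all $\lambda\in\R^3$,
\[
\int e^{\lambda\cdot x}g_n(x)\,dx\le\exp\big(\tfrac12(1+C\kappa_n)n|\lambda|^2\big).
\]
\item[\textbf{(ii)}] Let $0=s_0<\dots<s_r=n$ be real numbers, and suppose that $r\kappa_n\le c_0$. Under $\nu_n$, the joint density of the increments $B_{s_i}-B_{s_{i-1}}$ is at most $(1+Cr\kappa_n)\prod_i\gamma_i(x_i)$. Here $\gamma_i$ is a probability density which satisfies, with $t=s_i-s_{i-1}$,
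\[
\|\gamma_i\|_\infty\le Ct^{-3/2},\qquad \|\gamma_i-p_t\|_1\le C\kappa_n^{1/4},\qquad \int e^{\lambda\cdot x}\gamma_i\le e^{t|\lambda|^2}.
\]
\end{itemize}
\end{prop}

Let $\nu^x_n$ be $\nu_n$ conditioned on $B_n=x$. For $t\in\{\frac12,\frac32,\dots,n-\frac12\}$ let $q^x_t$ be the density of $B_t$ under $\nu^x_n$, and let $\bar q^x_t$ be the corresponding density for the Brownian bridge. Given $A\geq10$, we say that a block of length $n$ \emph{escapes} if
\[
\sup_{t\le n}\Big|B_t-\frac tnB_n\Big|>A\sqrt n .
\]

\begin{lemma}\label{l-good}
Fix $A\geq10$. There is $\eta=o(1)$ such that for every integer $1\le n\le\ell$ we can find a set $G_n\subset\{|x|\le100A\sqrt n\}$, whose complement in this ball has volume at most $\eta n^{3/2}$, and such that for $x\in G_n$,
\[
\Big|\frac{g_n(x)}{p_n(x)}-1\Big|\le\eta,\qquad \sum_t\|q^x_t-\bar q^x_t\|_2\le\eta n^{1/4},
\]
\[
\nu^x_n(\text{escape})\le Ce^{-cA^2}+\eta .
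\]
\end{lemma}

Both statements are proved in Section \ref{s-block}. We call a block, or its increment, \emph{good} if the increment lies in $G_n$. Blocks of length $\frac12$ contain no monomers and are always good. Since $\|\bar q^x_t\|_2\le C(t\wedge(n-t))^{-3/4}$, a good block satisfies
\begin{equation}\label{l2}
\sum_t\big(\|q_t^x\|_2+\|\bar q_t^x\|_2\big)\le Cn^{1/4}.
\end{equation}

We use the local lemma in the following form.

\begin{lemma}\label{lll}
Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that for each event, the events which share a variable with it (itself included) have total probability at most $\eta\le\frac14$. Let $\Omega_0$ be the event that none of them occurs, and let $\mu$ be the sum of their probabilities. Then
\[
P(\Omega_0)\geq e^{-(1+C\eta)\mu}.
\]
Suppose that $X\geq0$ is a function of some of the variables, and that the events which share a variable with $X$ have total probability at most $\eta$. Then $E[X\mid\Omega_0]\le(1+C\eta)E[X]$.
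\end{lemma}

These are \cite[Lemma 5.1.1]{AS} and \cite[Theorem 2.1]{HSS}, with the weight $(1+4\eta)P(G)$ assigned to each event $G$. The second assertion is stated there for indicators, and extends to $X$ by integrating over level sets.

\subsection{The limiting trajectories}

For a measure $\Pi'$ on paths, let $\rho_{\Pi'}$ be the density of $z(s)$ when $z$ has law $\Pi'$ and $s$ is uniform on $[0,1]$. Define
\[
\mathcal K(\Pi')=\frac12\int\!\!\int_0^1\dot z^2\,ds\,\Pi'(dz),\qquad \mathcal F(\Pi')=\mathcal K(\Pi')+\frac12\int\rho_{\Pi'}^2 .
\]
The substitution $\zeta^2=y^2+(h^2-y^2)\sin^2\theta$ gives
\[
\rho_{\Pi_*}(y)=\int_y^h\frac{e_*(\zeta)\,d\zeta}{\omega\sqrt{\zeta^2-y^2}}=\frac{\omega^2}2(h^2-y^2)+\rho_*(h)=\rho_*(y).
\]
A sine arc satisfies $\int\dot z^2=\omega^2\int z^2$. Hence
\begin{equation}\label{fstar}
\mathcal F(\Pi_*)=\int\Big(\frac{\omega^2y^2}2\rho_*+\frac12\rho_*^2\Big)=\alpha-\frac12\int\rho_*^2=F_* .
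\end{equation}

For small $\theta>0$ consider the law of $\zeta\sin((1-\theta)\omega s)$, with $\zeta$ conditioned to exceed $\theta$. Its occupation density is at most $\rho_*/((1-\theta)P(\zeta>\theta))$. So for small enough $\theta$, its value of $\mathcal F$ is less than $F_*+\delta/2$. The speeds of these paths are bounded below, so their individual occupation densities are uniformly bounded. By the law of large numbers in $L^2$, we can find $J\geq1$ and smooth paths $\phi_i:[0,1]\to[0,h)$, $i\in\{1,\dots,J\}^2$, with $\phi_i(0)=0$ and $\min\dot\phi_i>0$, whose empirical measure $\Pi_0$ satisfies
\begin{equation}\label{pi0}
\mathcal F(\Pi_0)\le F_*+\delta/2 .
\end{equation}
We write $\rho=\rho_{\Pi_0}$. Until the end of Section \ref{s-trial}, the constants $C,c$ may depend on these paths.

\subsection{A trial law for the skeleton}

Set
\[
A=\log(1/\eps),\qquad k=\lceil\eps^{-2}\rceil,\qquad R=200kA\sqrt\ell,\qquad H=R/\eps .
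\]
Let $k_0$ be the least integer such that $k_0u\ell\geq2H$ and the number of full blocks in a chain, minus $k_0$, is divisible by $k$. Then $k_0=O(1)$. We call the short blocks and the first $k_0$ full blocks \emph{initial}, and we let $T$ be the time at which they end. The later blocks are grouped into \emph{segments} of $k$ consecutive blocks.

Index the anchors by $\{1,\dots,L\sqrt\sigma\}^2$, and let the \emph{type} $i(a)$ of chain $a$ be its index modulo $J$. Let $U_a$ be independent and uniform on $[0,J\sigma^{-1/2}]^2\times[0,H]$. With $\mathbf e$ the vertical unit vector, define the \emph{guide} of chain $a$ by
\[
\Gamma_a(t)=x_a+\Big(Nu\,\phi_{i(a)}(t/N')+10A\sqrt{t\wedge\ell}\Big)\mathbf e+\frac{t\wedge T}{T}\,(R\mathbf e+U_a).
\]
In a time $n\le\ell$ the guide moves by at most $Cun+10A\sqrt n\le11A\sqrt n$. Its height increases at rate at least $cu$, and its total horizontal displacement is $o(\sqrt\ell)$. It follows that a ball of radius $r\geq\sqrt\ell$ contains at most
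\begin{equation}\label{count}
C\sigma r^2\cdot\frac{r}{u\ell}\le C\Big(\frac r{\sqrt\ell}\Big)^3\frac\eps\kappa
\end{equation}
of the points $\Gamma_a(\tau)$, where $a$ ranges over the chains and $\tau$ over the starting times of full blocks.

Given $(U_a)$, we sample the skeletons of the chains independently, in three steps.
\begin{enumerate}
\item The increment of an initial block of length $n$ is uniform among the good vectors within distance $\sqrt n/(k_0+10)$ of the increment of the guide.
\item The endpoint of each segment is uniform in the ball of radius $\sqrt\ell$ around the guide.
\item The $k-1$ interior skeleton points of each segment are sampled from the Brownian bridge between its ends, conditioned on all $k$ increments being good.
\end{enumerate}
The points chosen in the first two steps are called \emph{pins}. A pin at time $\tau$ is within $\sqrt{\tau\wedge\ell}$ of the guide. Before the conditioning in the third step, each increment is Gaussian, with covariance $(1-1/k)\ell I$ and mean of length at most $13A\sqrt\ell$. So the event on which we condition has probability at least $1-Cke^{-A^2}-o(1)\geq\frac12$. Since all increments are good, the skeleton points of a segment are within $R$ of the guide. So are the monomers of any of its blocks which do not escape.

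It remains to exclude local overcrowding. Take a grid in $\T\times\R$ with mesh between $\frac12\sqrt\ell$ and $\sqrt\ell$. For a grid point $y$, let $X_y$ be the number of full blocks which start within $300A\sqrt\ell$ of $y$. We claim that, given $(U_a)$ and the pins,
\begin{equation}\label{meanX}
E[X_y]\le C_1A^4\eps/\kappa .
\end{equation}
Indeed, the law of an interior skeleton point is at most twice an isotropic Gaussian law centered within $2\sqrt\ell$ of the guide. Here we use that the guide deviates from its chord by $o(\sqrt\ell)$ along a segment. Whatever its variance, such a Gaussian has density at most $Cr^{-3}$ at distance $r$ from its center. By \eqref{count}, the blocks whose guide point is within $600A\sqrt\ell$ of $y$ contribute at most $CA^3\eps/\kappa$, and so does each dyadic shell beyond that distance. There are at most $C\log k\le CA$ shells up to distance $2R$, and more distant blocks contribute nothing. This proves \eqref{meanX}.

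Call $y$ \emph{crowded} if $X_y>2C_1A^4\eps/\kappa$. Given $(U_a)$ and the pins, the segments are independent, and each contributes at most $k$ to $X_y$. By Chebyshev's inequality, $y$ is crowded with probability $O(\kappa)=o(1)$. Each of these events shares a segment with $O(1)$ others, and each segment affects $O(1)$ of them. There are $O(MNu^2)$ segments. Hence Lemma \ref{lll} gives
\begin{equation}\label{nocrowd}
P\big(\text{no point is crowded}\mid(U_a),\text{pins}\big)\geq e^{-o(MNu^2)} .
\end{equation}

We define the trial law $\hat P$ by sampling $(U_a)$ and the pins as above, and then performing the third step conditioned on no point being crowded. By Lemma \ref{lll}, this last conditioning increases the mean of a nonnegative function of two segments by a factor of at most $1+o(1)$.

Let $\mathcal L$ be the density of the skeleton under $P^*$, divided by its density under $\hat P$ given $(U_a)$.

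\begin{prop}\label{p-trial}
For all small enough $\eps$,
\begin{itemize}
\item[\textbf{(i)}] $\hat E[\log\mathcal L]\geq-MNu^2\big(\mathcal K(\Pi_0)+CA\eps+o(1)\big)$,
\item[\textbf{(ii)}] $\hat E[\log\Sigma]\geq-MNu^2\big(\frac12\int\rho^2+CA^4\eps+o(1)\big)$.
\end{itemize}
\end{prop}

We prove this in Section \ref{s-trial}.

\subsection{Proof of Proposition \ref{p-lower}}

By \eqref{factor} and Jensen's inequality,
\[
\log\frac Z{\sZ^M}=\log E^*[\Sigma]\geq\log\hat E[\mathcal L\Sigma]\geq\hat E[\log\mathcal L]+\hat E[\log\Sigma].
\]
Since $A^4\eps\to0$ as $\eps\to0$, the result follows from Proposition \ref{p-trial} and \eqref{pi0}. \qed

\section{Proof of Proposition \ref{p-trial}}\label{s-trial}

\begin{proof}[Proof of Proposition \ref{p-trial}(i)]
By \eqref{nocrowd} we may ignore the conditioning on crowding. Then $\mathcal L$ is a product over initial blocks and segments. By Lemma \ref{l-good}, the factor of an initial block is bounded below by a positive constant depending on $\eps$. These blocks cost $O(M\log N)=o(MNu^2)$ in total.

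Consider a segment of type $i$, with rescaled time interval $I\subset[0,1]$ and displacement $x$. For its $k$ good increments, $\prod g_\ell\geq\frac12\prod p_\ell$. So its factor is at least
\[
c\,\ell^{3/2}p_{k\ell}(x)\geq c\,k^{-3/2}e^{-|x|^2/(2k\ell)} .
\]
We have $|x|\le Nu\int_I\dot\phi_i+2\sqrt\ell$ and $|I|=k\ell/N'$. By the Cauchy--Schwarz inequality,
\[
\frac{|x|^2}{2k\ell}\le\frac{Nu^2}2\int_I\dot\phi_i^2+C .
\]
A chain has at most $N/(k\ell)\le2\eps Nu^2$ segments, and $\log k\le CA$. Each type accounts for a fraction $J^{-2}+o(1)$ of the chains. Summing over all segments proves (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-trial}(ii)]
\textbf{Step 1: a fixed skeleton.} Fix a skeleton sampled from $\hat P$. Under $P^*$, the blocks are conditionally independent.

If no block escapes, then both walls are respected. Indeed, an initial block of length $n\geq1$ which starts at time $\tau$ has $n\le2(\tau\wedge\ell)$, and both of its ends are above height $9A\sqrt{\tau\wedge\ell}$. A later block is within $R$ of a guide whose height exceeds $R$. All heights are at most $Nu\max_i\phi_i(1)+O(\sqrt\ell)<hNu$. Also, since $\sqrt\ell=o(L)$, no block interacts with its own periodic images.

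For each pair of distinct blocks $b,b'$ take an independent uniform variable on $[0,1]$. We say that $b$ and $b'$ \emph{collide} if neither escapes and this variable exceeds the product of the factors $1-f$ between their monomers. Then $\Sigma$ is at least the probability that there are no escapes and no collisions. Blocks of length $\frac12$ play no role here.

Let $m_b$ be the expected monomer density of $b$ on the event that $b$ does not escape, and let $n_b$ be its length. By \eqref{l2} and Young's inequality,
\begin{equation}\label{coll}
P(b,b'\text{ collide})\le\ip{m_b,f*m_{b'}}\le Cv(n_bn_{b'})^{1/4}\le C\kappa .
\end{equation}
The inner product vanishes unless the two blocks start within $203A\sqrt\ell$ of each other. For a given $b$ there are at most $CA^4\eps/\kappa$ such full blocks $b'$, because no point is crowded. The short blocks $b'$ which matter belong to at most $C\sigma A^2\ell$ chains. By summing a geometric series, each of these chains contributes at most $C\kappa$, and $\sigma\ell\kappa\le\eps^{3/2}$. Therefore
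\begin{equation}\label{degree}
\sum_{b'\neq b}\ip{m_b,f*m_{b'}}\le CA^4\eps\qquad\text{for every }b .
\end{equation}
Each block escapes with probability at most $Ce^{-cA^2}+o(1)\le\eps^2$, and there are at most $2MNu^2/\eps$ blocks. Lemma \ref{lll} now yields
\begin{equation}\label{sigma-low}
\log\Sigma\geq-(1+CA^4\eps)S-C\eps MNu^2,\qquad S:=\sum_{\{b,b'\}}\ip{m_b,f*m_{b'}} .
\end{equation}

\textbf{Step 2: the mean of $S$.} Call a block \emph{late} if it comes after the first segment of its chain. By \eqref{degree}, the pairs containing a block which is not late contribute $O(M\log N)$ to $S$. The guide rises at rate at least $cu$, so a late block can interact with only $O(1)$ late blocks of its own chain. By \eqref{coll} these pairs contribute $O(\kappa MNu^2)$. Both terms are $o(MNu^2)$.

For the other pairs we remove the conditioning on crowding, at the price of a factor $1+o(1)$. The chains are then independent. Let $m$ be the mean of $\sum_{b\text{ late}}m_b$ under this law. We obtain
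\begin{equation}\label{meanS}
\hat E[S]\le(1+o(1))\frac v2\|m\|_2^2+o(MNu^2).
\end{equation}

The monomer at a late time $t$ in a chain $a$ of type $i$ has position
\[
x_a+U_a+\big(Nu\,\phi_i(t/N')+10A\sqrt\ell+R\big)\mathbf e+\xi .
\]
On the event that its block does not escape, $|\xi|\le R$. The pair formed by $\xi$ and this event is independent of $U_a$, and its law depends only on $(i,t)$.

The horizontal projections of $x_a+U_a$, over the chains of one type, are uniform on squares which tile $\T$. The only exception is along two seams, where up to four squares overlap if $J$ does not divide $L\sqrt\sigma$. The height of $U_a$ is uniform on $[0,H]$. Hence, at a point $y$ of height $y_3$,
\[
m(y)\le\chi(y)\frac{\sigma}{J^2H}\sum_i\#\{t:Nu\,\phi_i(t/N')\in y_3+I\}.
\]
Here $I$ is a fixed interval of length $H+2R=(1+2\eps)H$, and $\chi\le4$ is a function on $\T$ which equals $1$ outside a set of area $o(L^2)$. Let $\bar\rho(y_3)$ be the average of $\rho$ over the interval $(y_3+I)/(Nu)$. Since each $\phi_i$ is increasing, we get
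\[
m(y)\le\chi(y)\frac\sigma u\big((1+2\eps)\bar\rho(y_3)+o(1)\big).
\]
The function $m$ vanishes outside $0\le y_3\le hNu$, and averaging does not increase the $L^2$ norm. Also $vL^2Nu(\sigma/u)^2=MNu^2$. It follows that
\[
\frac v2\|m\|_2^2\le MNu^2\Big(\frac{(1+2\eps)^2}2\int\rho^2+o(1)\Big).
\]
Together with \eqref{sigma-low} and \eqref{meanS}, this proves (ii).
\end{proof}

\section{Upper Bound on the Interaction}\label{s-upper}

From now on $A$ is a large constant which is chosen before $\eps$. For a block $b$, let $y_b$ be the height of its starting point divided by $Nu$.

\begin{prop}\label{p-upper}
Let $W:\R\to[0,\infty)$ be continuous with compact support, and let $\delta>0$. If $A$ is large enough and then $\eps$ is small enough, then for almost every skeleton,
\[
\log\Sigma\le-u^2\ell\sum_{b\text{ full and good}}W(y_b)+MNu^2\Big(\frac12\int_0^DW^2+\delta\Big).
\]
\end{prop}

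We will use Janson's version of Suen's inequality \cite[Theorem 2]{Ja}. Let $(I_i)$ be finitely many indicator variables with a dependency graph $\sim$. This means that two disjoint subfamilies with no edge between them are independent. Then
\begin{equation}\label{suen}
P\Big(\sum_iI_i=0\Big)\le\exp\big(-\mu+\Delta e^{2d}\big),
\end{equation}
where $\mu=\sum_iE[I_i]$, $\Delta=\sum_{\{i,j\}:i\sim j}E[I_iI_j]$ and $d=\max_i\sum_{j\sim i}E[I_j]$.

We may assume that $W\not\equiv0$. Tile $\T\times\R$ by cubes of side $r=(1+o(1))A^2\sqrt\ell$, and let
\[
n_0=\Big\lceil\frac{4\|W\|_\infty u^2r^3}{v\ell}\Big\rceil,\qquad\text{so that}\quad n_0\kappa\le C_{A,W}\,\eps .
\]

\begin{lemma}\label{l-cell}
Consider $n\le2n_0$ good full blocks which start in the same cube. Let $\Sigma'$ be the conditional mean, given the skeleton, of the product of the factors $1-f$ between different blocks of this group. If $\eps$ is small enough, depending on $A$ and $W$, then
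\[
-\log\Sigma'\geq\Big(1-\frac CA\Big)\frac{v\ell^2n^2}{2r^3}-\big(C_{A,W}\,\eps^2+o(1)\big)n .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p-upper}]
Call a cube \emph{inner} if it is within $102A\sqrt\ell$ of the slab between the walls. A good full block which starts in any other cube must escape in order to respect the walls. For large $A$ and small $\eps$, this has conditional probability at most $\frac12\le e^{-u^2\ell W(y_b)}$.

Now consider the good full blocks which start in an inner cube. Write $\beta=1-C/A\geq\frac12$ for the factor in Lemma \ref{l-cell}. If there are more than $2n_0$ blocks, we split them into groups with sizes $n\in[n_0,2n_0]$. For each such group, the choice of $n_0$ gives
\[
\beta\frac{v\ell^2n^2}{2r^3}\geq u^2\ell\|W\|_\infty n .
\]
Otherwise we keep them as one group of size $n$. If $w$ is the maximum of $W$ over the rescaled heights of the cube, then
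\[
\beta\frac{v\ell^2n^2}{2r^3}\geq u^2\ell wn-\frac{u^4w^2r^3}{2\beta v}.
\]
Since $r=o(Nu)$ and $L^2Nu^5/v=MNu^2$, the sum of the last term over all inner cubes is
\[
MNu^2\Big(\frac1{2\beta}\int_0^DW^2+o(1)\Big).
\]

We discard all other factors in $\cE^*$. The groups, and the blocks outside the inner cubes, are conditionally independent. There are at most $2MNu^2/\eps$ blocks, so the errors in Lemma \ref{l-cell} add up to $(C_{A,W}\,\eps+o(1))MNu^2$. The proposition follows by choosing $A$ large and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-cell}]
Lift the blocks to $\R^3$ so that they start in the same cube, and discard the periodic images. We also discard all monomers except those at times in $[\ell/A,\ell-\ell/A]$ within their block. This can only increase $\Sigma'$. For good $x$ we have $g_\ell(x)\geq c_A\ell^{-3/2}$. So Proposition \ref{p-block}(ii) bounds the conditional density of one remaining monomer, and the joint density of two of them at times $t\neq s$ in the same block, by
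\begin{equation}\label{dens}
C_A\ell^{-3/2}\qquad\text{and}\qquad C_A\ell^{-3/2}|t-s|^{-3/2}.
\end{equation}

Using independent uniform variables, define indicators $I_{bb'}$ whose mean, given the blocks, is $1-\prod(1-f)$. The product is over the remaining monomers of $b$ and $b'$. Then $\Sigma'\le P(\sum I_{bb'}=0)$. We get a dependency graph by joining two pairs when they share a block. By \eqref{dens}, the mean of $I_{bb'}$ given the block $b$ is at most $C_Av\ell^2\ell^{-3/2}=C_A\kappa$. Thus in \eqref{suen},
\[
d\le C_An\kappa\le1,\qquad \Delta\le C_An^3\kappa^2\le C_{A,W}\,\eps^2n .
\]

It remains to bound $\mu$ from below. Let $f_{tt'}$ be the value of $f$ for monomer $t$ of $b$ and monomer $t'$ of $b'$. By Bonferroni's inequality,
\[
E[I_{bb'}]\geq\sum_{t,t'}E[f_{tt'}]-\sum_{(t,t')\neq(s,s')}E[f_{tt'}f_{ss'}].
\]
In the second sum, condition on the block with the smaller time gap and apply \eqref{dens} to the other block. Each term is at most $C_Av^2\ell^{-3/2}(|t-s|\vee|t'-s'|)^{-3/2}$, so the sum is at most $C_A\kappa^2$.

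Let $\bar m_b$ be the expected density of the remaining monomers of $b$ when $b$ is replaced by the Brownian bridge with the same ends. Since $f$ is supported in the unit ball,
\[
\|f*\bar m_b-v\bar m_b\|_2\le v\|\nabla\bar m_b\|_2\le C_Av\ell^{-1/4}.
\]
Together with Lemma \ref{l-good} and \eqref{l2}, this shows that the first sum equals $v\ip{\bar m_b,\bar m_{b'}}+o(\kappa)$. We have $v\|\bar m_b\|_2^2\le C\kappa$ and $n\kappa=O(1)$. Hence
\[
\mu\geq\frac v2\Big\|\sum_b\bar m_b\Big\|_2^2-o(n).
\]
Each $\bar m_b$ gives mass at least $(1-C/A)\ell$ to the concentric cube of side $r+202A\sqrt\ell\le(1+C/A)r$. By the Cauchy--Schwarz inequality, $\|\sum_b\bar m_b\|_2^2\geq(1-C/A)n^2\ell^2/r^3$. The lemma now follows from \eqref{suen}.
\end{proof}

\section{Tail Estimates}\label{s-tail}

Let $\bar z^a\in C[0,1]$ be the linear interpolation of the values $\bar z^a(\tau/N')=Y^a_\tau/(Nu)$ at the cut times $\tau$. For a function $\psi$ on $\R$ and for $s\in[0,1]$, define
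\[
\ip\psi(z)=\frac\ell N\sum_\tau\psi\big(z(\tau/N')\big),\qquad d_s(z)=z(s)-z(1)\sin(\omega s),
\]
where the sum is over the starting times of the full blocks. Let
\[
\Lambda(\psi)=\frac12\int_0^D\Big(\alpha-\frac{\omega^2y^2}2+\psi(y)\Big)_+^2dy-\alpha .
\]

\begin{prop}\label{p-laplace}
Let $\psi$ be bounded and continuous, let $s\in[0,1]$, and let $\delta>0$. For all small enough $\eps$,
\[
E^*\Big[\cE^*\exp\Big(Nu^2\sum_a\big(\ip\psi+\tfrac1{20}d_s^2\big)(\bar z^a)\Big)\Big]\le e^{MNu^2(\Lambda(\psi)+\delta+o(1))}.
\]
\end{prop}

\begin{proof}
We start with a form of Wirtinger's inequality. If $z(0)=0$, then
\begin{equation}\label{wirt}
\omega^2\int_0^1z^2+\frac15d_s(z)^2\le\int_0^1\dot z^2 .
\end{equation}
To see this, expand $z$ in the functions $\sin((2j-1)\omega\,\cdot)$, $j\geq1$, and let $z_1$ be the sum of the terms with $j\geq2$. Then $\int\dot z^2-\omega^2\int z^2\geq\frac89\int\dot z_1^2$, while $d_s(z)^2=d_s(z_1)^2\le4\int\dot z_1^2$.

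Choose $\theta\in(0,\frac12)$ so small that the function
\[
W(y)=\Big(\alpha-(1-\theta)\frac{\omega^2y^2}2+\psi(y)\Big)_+
\]
satisfies $\frac12\int_0^DW^2-\alpha\le\Lambda(\psi)+\delta/3$. Apply Proposition \ref{p-upper} with $\delta/3$. We have $\psi-W\le-\alpha+(1-\theta)\omega^2y^2/2$ and $\ip1\to1$, and the chains are independent under $P^*$. So it suffices to prove, for one chain, that
\begin{equation}\label{onechain}
E^*\exp\Big(\frac{Nu^2}2\mathcal Q(\bar z)+\eps\|W\|_\infty K\Big)\le e^{(\delta/3+o(1))Nu^2}.
\end{equation}
Here $K$ is the number of its full blocks which are not good, and
\[
\mathcal Q=(1-\theta)\omega^2\ip{y^2}+\tfrac1{10}d_s^2 .
\]

We use H\"older's inequality with exponents $1+\theta$ and $1+1/\theta$. The Riemann sum $\ip{y^2}(z)$ is at most $\int z^2+C(\ell/N)\int\dot z^2$. So \eqref{wirt} gives $\mathcal Q(z)\le(1-\theta+o(1))\int\dot z^2$. Let $\xi_j$ be the height increment of the $j$-th block divided by $((1+C\kappa)n_j)^{1/2}$, where $n_j$ is its length. These variables are independent, and $E^*e^{\lambda\xi_j}\le e^{\lambda^2/2}$ by Proposition \ref{p-block}(i). Moreover $Nu^2\int\dot{\bar z}^2=(1+o(1))|\xi|^2$. Therefore
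\[
(1+\theta)Nu^2\mathcal Q(\bar z)=\xi\cdot\mathsf S\xi
\]
for a symmetric matrix with $0\le\mathsf S\le1-\theta^2/2$. Its trace is the mean of the left side when the $\xi_j$ are replaced by standard Gaussians. In that case each value of $\bar z$ has variance at most $2/(Nu^2)$, so $\operatorname{tr}\mathsf S\le C$. If $G$ is an independent standard Gaussian vector, then
\[
E^*e^{\xi\cdot\mathsf S\xi/2}=EE^*e^{\xi\cdot\mathsf S^{1/2}G}\le Ee^{G\cdot\mathsf SG/2}=\det(1-\mathsf S)^{-1/2}\le e^{C/\theta^2}.
\]

Next, $K$ is binomial with at most $N/\ell$ trials. By Lemma \ref{l-good}, its success probability is at most $Ce^{-cA^2}+o(1)$. If $(1+1/\theta)\eps\|W\|_\infty\le1$, the second H\"older factor is therefore at most
\[
\exp\big(C\|W\|_\infty(e^{-cA^2}+o(1))Nu^2\big).
\]
For large $A$ this proves \eqref{onechain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
On $[0,D]$ we have $(\alpha-\omega^2y^2/2)_+=\rho_*$, where $\rho_*$ is extended by zero. So $\Lambda(0)=-F_*$ by \eqref{fstar}. By Propositions \ref{p-lower} and \ref{p-laplace}, for small $\eps$ all limit points of $(MNu^2)^{-1}\log(Z/\sZ^M)$ are within $\delta$ of $-F_*$. It remains to show that $\log\sZ=\log\sz_N+o(Nu^2)$.

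Clearly $\sz_N\le\sZ$. For the other direction, fix a large integer $j$ and replace $(\sigma,L,\eps)$ by $(\sigma/j^6,j^3L,\eps/j^4)$. This preserves \eqref{regime}, $M$, $\ell$ and $\sZ$, and it replaces $u$ by $u/j^2$. The new partition function is still at most $\sz_N^M$. So Proposition \ref{p-lower} gives
\[
\log\sz_N\geq\log\sZ-(F_*+2)Nu^2/j^4 .
\]
Since $j$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\psi$ be bounded and Lipschitz, let $s\in[0,1]$, and let $\beta>0$. For $|t|\le1$ we have
\[
\Lambda(t\psi)\le-F_*+t\int\psi\rho_*+C_\psi t^2 .
\]
Propositions \ref{p-lower} and \ref{p-laplace}, together with Markov's inequality, show that for small $\eps$,
\[
Q\Big(\frac1M\sum_a\big(t\ip\psi+\tfrac1{20}d_s^2\big)(\bar z^a)>t\int\psi\rho_*+C_\psi t^2+3\delta\Big)\to0 .
\]
We use this with $t=\pm t_0$ and $t=0$, choosing first $t_0$, then $\delta$ and then $\eps$ small. With $Q$-probability tending to one, we get
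\begin{equation}\label{conc}
\Big|\frac1M\sum_a\ip\psi(\bar z^a)-\int\psi\rho_*\Big|\le\beta,\qquad\frac1M\sum_ad_s(\bar z^a)^2\le\beta .
\end{equation}

Next we pass from the skeleton to the monomers. For $r>0$, call chain $a$ \emph{rough} if $|Y^a_t-Y^a_{t'}|>\beta Nu$ for some $t,t'\in\frac12\Z\cap[0,N']$ with $|t-t'|\le rN$. Such an increment consists of complete blocks and at most two partial blocks. So Proposition \ref{p-block} gives $E^*e^{\lambda(Y_t^a-Y_{t'}^a)}\le Ce^{\lambda^2|t-t'|}$. By \eqref{regime}, a chain is rough with $P^*$-probability at most
\[
CN^2e^{-\beta^2Nu^2/(4r)}\le e^{-\beta^2Nu^2/(8r)} .
\]
By \eqref{factor} and Proposition \ref{p-lower}, $Q\le e^{(F_*+2)MNu^2}P^*$. Hence
\[
Q(\text{more than }\beta M\text{ chains are rough})\le2^Me^{(F_*+2-\beta^3/(8r))MNu^2},
\]
which tends to zero if $r$ is small enough.

If chain $a$ is not rough, then $\|z^a-\bar z^a\|_\infty\le\beta$, and $z^a$ oscillates by at most $\beta$ on intervals of length $r/2$. Moreover
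\[
\Big|\ip\psi(\bar z^a)-\int_0^1\psi(z^a)\Big|\le C_\psi\beta+o(1).
\]
Since $\beta$ is arbitrary, the mean measures of $\Pi$ are tight on $C[0,1]$, and so the laws of $\Pi$ are tight.

Let $\Pi_\infty$ be a subsequential limit in law. Apply \eqref{conc} to all rational $s$ and to a countable measure-determining family of functions $\psi$. We find that, almost surely, $\Pi_\infty$ is carried by paths $\zeta\sin(\omega\,\cdot)$ and has occupation density $\rho_*$. Thus $\zeta\in[0,h]$, and for every $j\geq1$,
\[
\int\zeta^j\,d\Pi_\infty\cdot\int_0^1\sin^j(\omega s)\,ds=\int y^j\rho_*(y)\,dy .
\]
The same identities hold for $\Pi_*$. They determine the law of $\zeta$, so $\Pi_\infty=\Pi_*$.
\end{proof}

\section{Proof of Proposition \ref{p-block} and Lemma \ref{l-good}}\label{s-block}

Gaussian estimates for the three-dimensional Edwards model at weak coupling go back to Bovier, Felder and Fr\"ohlich \cite{BFF} and Bolthausen \cite{Bo}. We need bounds which are uniform in $f$, and we obtain them by a direct induction.

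\begin{proof}[Proof of Proposition \ref{p-block}]
Let $\Phi_n(\lambda)=\int e^{\lambda\cdot x}g_n$, and let $\hat g_n$ be the characteristic function of $g_n$. Note that $g_n$ is even. We claim that there are absolute constants $K_1,K_2,K_3,c_0$ such that, whenever $\kappa_n\le c_0$,
\begin{align}
(1-K_1\kappa_n)\,\sz_s\sz_{n-s}&\le\sz_n\qquad(0<s<n),\label{ia}\\
\log\Phi_n(\lambda)&\le\tfrac12(1+K_2\kappa_n)n|\lambda|^2,\label{ib}\\
|\hat g_n(\xi)-\hat p_n(\xi)|&\le K_3\kappa_n^{1/2}\min(24,n|\xi|^2),\label{ic}\\
\|g_n\|_\infty&\le n^{-3/2}.\label{id}
\end{align}
The constants are chosen in the order listed, with $c_0$ small in terms of the others. All four claims hold for $n=1$, since $\nu_1$ is Wiener measure. Let $n\geq2$, and assume them for all smaller lengths.

Once \eqref{ia} is known up to length $m$, dropping the interaction across $j$ integer cut times gives
\begin{equation}\label{dom}
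\nu_m\le(1-K_1\kappa_m)^{-j}\,\nu_{m_0}\otimes\dots\otimes\nu_{m_j}.
\end{equation}
Here $m_0,\dots,m_j$ are the lengths of the pieces, and the product is the law of their independent concatenation.

\textbf{Step 1: proof of \eqref{ia}.} Under $\nu_s\otimes\nu_{n-s}$, let $\chi$ be the product of the factors $1-f$ between the two pieces. Then $\sz_n=\sz_s\sz_{n-s}E[\chi]$. For $m<n$, the bounds \eqref{dom} and \eqref{id} show that the $i$-th monomer under $\nu_m$ has density at most $2g_{i-1}*p_{1/2}\le Ci^{-3/2}$, where $g_0$ is the unit mass at the origin. By time reversal, the same bound holds for the $i$-th monomer from the end, seen from the endpoint. The two pieces are independent, so
\[
E[1-\chi]\le Cv\sum_{i,j\le n}(i\vee j)^{-3/2}\le K_1\kappa_n .
\]

\textbf{Step 2: proof of \eqref{ib}.} Take $s=\lfloor n/2\rfloor$ and $s'=n-s$, so that both lie in $[n/3,2n/3]$. Let $X$ be the endpoint under $\nu_s\otimes\nu_{s'}$. Since $\cosh\geq1$ and $\chi\le1$,
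\[
\Phi_n-1=\frac{E[\chi(\cosh(\lambda\cdot X)-1)]}{E[\chi]}\le(1+2K_1\kappa_n)(\Phi_s\Phi_{s'}-1).
\]
By Bernoulli's inequality, $\Phi_n\le(\Phi_s\Phi_{s'})^{1+2K_1\kappa_n}$. If $K_2=25K_1$ and $K_2c_0\le1$, then
\[
(1+2K_1\kappa_n)\big(1+\sqrt{2/3}\,K_2\kappa_n\big)\le1+K_2\kappa_n ,
\]
which proves \eqref{ib}.

\textbf{Step 3: proof of \eqref{ic}.} With the same notation,
\[
\hat g_n-\hat g_s\hat g_{s'}=E\Big[\Big(1-\frac\chi{E[\chi]}\Big)\big(1-\cos(\xi\cdot X)\big)\Big].
\]
We have $\operatorname{Var}\chi\le E[1-\chi]\le K_1\kappa_n$, and $E|X|^4\le Cn^2$ by \eqref{ib}. Write $b=\kappa_n^{1/2}\min(24,n|\xi|^2)$. By the Cauchy--Schwarz inequality, the right side is at most $C_2b$ in absolute value, where $C_2$ does not depend on $K_3$. Next,
\[
|\hat g_s\hat g_{s'}-\hat p_n|\le|\hat g_s-\hat p_s|\,|\hat g_{s'}|+\hat p_s\,|\hat g_{s'}-\hat p_{s'}| .
\]
If $n|\xi|^2\le24$, this is at most $(2/3)^{1/4}K_3b$. If $n|\xi|^2>24$, then $\hat p_s,\hat p_{s'}\le e^{-4}$, and $|\hat g_{s'}|\le\frac14$ for small $c_0$. In that case it is at most $\frac12K_3b$. So \eqref{ic} holds with $K_3=11C_2$.

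\textbf{Step 4: proof of \eqref{id}.} If $n=2$, let $\tilde g=p_2$. Otherwise let $\tilde g=g_{n_1}*g_{n_2}*g_{n_3}$, where $n_1+n_2+n_3=n$ and each $n_i\geq n/5$. By \eqref{dom}, $g_n\le(1+C\kappa_n)\tilde g$. We write $\hat g_{n_1}\hat g_{n_2}\hat g_{n_3}-\hat p_n$ as a telescoping sum of three terms. In each term we bound the difference by \eqref{ic}, and we bound the other two factors in $L^2$, using $\|g_m\|_2^2\le\|g_m\|_\infty$. Fourier inversion gives
\[
\|\tilde g-p_n\|_\infty\le C\kappa_n^{1/2}n^{-3/2}.
\]
Since $\|p_n\|_\infty=(2\pi n)^{-3/2}$, this proves \eqref{id} for small $c_0$. The induction is complete, and \eqref{ib} is part (i).

\textbf{Step 5: proof of (ii).} Step 4 gives $\|g_n-\tilde g\|_1\le C\kappa_n$, and also
\[
\|\tilde g-p_n\|_1=2\int(p_n-\tilde g)_+\le2\int\big(C\kappa_n^{1/2}n^{-3/2}p_n\big)^{1/2}\le C\kappa_n^{1/4}.
\]
Hence $\|g_n-p_n\|_1\le C\kappa_n^{1/4}$. Now apply \eqref{dom} with cuts at all the times $\lfloor s_i\rfloor$ and $\lceil s_i\rceil$. A piece which has some $s_i$ in its interior has length one, and so it is a Brownian motion. Under the product law the increments are therefore independent. The $i$-th one has density $\gamma_i=g_m*p_{t-m}$ for an integer $m\in[0,t]$. Since $m\vee(t-m)\geq t/2$, the three bounds in (ii) follow from the bounds on $g_m$.
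\end{proof}

\begin{proof}[Proof of Lemma \ref{l-good}]
On the ball $\{|x|\le100A\sqrt n\}$ we have $p_n\geq c_An^{-3/2}$. Since $\|g_n-p_n\|_1\le C\kappa^{1/4}$, the first property holds outside a set of volume $o(n^{3/2})$, with a suitable $\eta=o(1)$. Let $G'$ be the part of the ball where $g_n\geq p_n/2$.

By Proposition \ref{p-block}(ii), the joint density of the path at $r$ times, the last of which is $n$, is within $C_r\kappa^{1/4}$ in $L^1$ of the Brownian one. So the two conditional densities given $B_n=x$ are within $2C_r\kappa^{1/4}$ in $L^1$, on average with respect to $g_n(x)\,dx$.

For $x\in G'$, the same proposition bounds $q^x_t$ by $C_A(t\wedge(n-t))^{-3/2}$, and $\bar q^x_t$ obeys this bound as well. Using $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ and Jensen's inequality, we get
\[
\int_{G'}\sum_t\|q^x_t-\bar q^x_t\|_2\,g_n(x)\,dx\le C_A\kappa^{1/8}n^{1/4}.
\]

Finally, divide $[0,n]$ into $r\geq100A$ equal intervals. Under $\nu_n$ we have $E|B_t-B_s|^4\le C(t-s)^2$. By Kolmogorov's continuity estimate, the probability that the path oscillates by more than $\sqrt n$ on one of the intervals is at most $C/r$. Outside this event, a block with increment in $G'$ can escape only if it deviates from its chord by $(A-2)\sqrt n$ at a division point. For the Brownian bridge this has probability at most $Ce^{-cA^2}$. Hence
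\[
\int_{G'}\big(\nu^x_n(\text{escape})-Ce^{-cA^2}\big)_+\,g_n(x)\,dx\le\frac Cr+C_r\kappa^{1/4}.
\]
As $r$ is arbitrary, the left side is $o(1)$, uniformly in $n\le\ell$. Since $g_n\geq c_An^{-3/2}$ on $G'$, Markov's inequality applied to the last two displays completes the proof.
\end{proof}

\appendix
\section{Heuristics for the scales}

This appendix is not used in the proofs. If the brush has height $R$, then its monomer density is about $\sigma N/R$. A chain pays about $R^2/N$ for stretching and about $v\sigma N^2/R$ for its contacts with other chains. These two costs balance when $R\approx N(v\sigma)^{1/3}=Nu$.

The drift $u$ becomes visible after about $u^{-2}$ steps. Two adjacent pieces of a chain of this length touch about $v/u$ times. So when $\sigma\gg v^2$, the chain begins to stretch before its self-avoidance can change its shape.

In the mean field $\rho$, an optimal path solves $\ddot z=\rho'(z)$, with $z(0)=0$ and $\dot z(1)=0$. If free ends occur at every height, then a particle released from rest must reach the wall in unit time, wherever it starts. This is the property of a harmonic oscillator with frequency $\pi/2$, and it leads to the parabola in \eqref{profile}. This argument is due to Milner, Witten and Cates \cite{MWC}.

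\end{document}
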